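\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\D{\partial}
\def\uu{{\mathbf u}}
\def\vv{{\mathbf v}}
\def\ww{{\mathbf w}}
\def\ff{{\mathbf f}}
\def\FF{{\mathcal F}}
\def\GG{{\mathcal G}}
\def\NN{{\mathcal N}}
\def\LL{{\mathcal L}}
\def\DD{{\mathcal D}}
\def\tO{\tilde O}
\def\les{\lessapprox}
\def\mm{{\mathsf m}}
\def\kk{{\mathsf k}}
\def\cc{{\mathsf c}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\begin{abstract}
We prove that the two dimensional gravity water waves equations in infinite depth are ill-posed above the scaling regularity $s=1$. We construct arbitrarily small initial data, with velocity in $H^s$ and surface in $H^{s+\frac12}$ for every $s<\frac98$, which admit a continuum of solutions of the same regularity. These solutions are irrotational and unforced, and each is a strong limit of smooth solutions. The proof uses an infinite chain of wave packets, in which the Benjamin--Feir instability of each packet triggers that of the next through the pressure.
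\end{abstract}

\title{Non-uniqueness for gravity water waves above scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

We study an incompressible, irrotational fluid in two dimensions, of infinite depth, moving under gravity and without surface tension. The fluid fills the region $\{y<\eta(t,x)\}$, $x \in \R$, and its velocity is the gradient of a harmonic function $\phi$. With gravity normalized to $1$, the equations are
\begin{equation}\label{euler}
\D_t\eta=\D_y\phi-\D_x\eta\,\D_x\phi,\qquad \D_t\phi+\tfrac12|\nabla\phi|^2+\eta=0\qquad\text{on }y=\eta(t,x).
\end{equation}
Following \cite{Ai19}, regularity $s$ means that the surface is in $H^{s+\frac12}$ and the trace of the velocity is in $H^s$. The scale invariant exponent is $s=1$.

Well-posedness for large data in Sobolev spaces is due to Wu \cite{Wu97}. Using energy estimates, Alazard--Burq--Zuily \cite{ABZ14} reached $s>\frac32$, and Hunter--Ifrim--Tataru \cite{HIT} reached $s=\frac32$. Strichartz estimates lowered the threshold by $\frac1{24}$ in \cite{ABZ18}, and by $\frac1{10}$ and then $\frac18$ in the work of Ai \cite{Ai19}, \cite{Ai20}. The balanced cubic estimates of Ai--Ifrim--Tataru \cite{AIT} lowered it to $\frac54$ for small slopes. In higher dimensions, for data small in a critical norm, Ifrim--Pineau--Tataru \cite{IPT} have recently come within $\frac1{12}$ derivative of scaling for three dimensional fluids, and have obtained the whole range above scaling in dimensions four and higher.

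Much less is known in the negative direction. The smoothness of the flow map was examined in \cite{CMSW}. In \cite[Section 1.2]{ABZ18} it is asked whether scaling is the only threshold relevant to the Cauchy problem, and the proof of any ill-posedness result is recorded as an open problem. The purpose of this article is to show that in two dimensions scaling cannot be reached, because uniqueness fails up to $\frac18$ derivative above it.

\subsection{Reformulation of the Equations}

The state of the fluid is determined by $\eta$ and $\psi=\phi|_{y=\eta}$ \cite{Zak}. We write $(V,B)=\nabla\phi|_{y=\eta}$. Our proofs use the holomorphic coordinates of \cite{HIT}. Let $Z=\alpha+W$ map the lower half plane conformally onto the fluid, and let $Q$ be the complex potential as a function of $\alpha$. Let $P$ be the projection to negative frequencies, so that $Pg(\alpha)=\frac1{2\pi i}\int_\R\frac{g(\beta)}{\alpha-\beta}\,d\beta$ for $\Im\alpha<0$. Then \eqref{euler} becomes
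\begin{equation}\label{ww}
W_t=-F(1+W_\alpha),\qquad Q_t=iW-FQ_\alpha-K,
\end{equation}
where
$$Y=\frac{W_\alpha}{1+W_\alpha},\quad R=\frac{Q_\alpha}{1+W_\alpha},\quad M=P[\bar RY-R\bar Y],\quad K=P[R\bar R],\quad F=R+M.$$
At the point $x=\alpha+\Re W$ we have $\eta=\Im W$, $\psi=\Re Q$ and $V-iB=R$. We abbreviate \eqref{ww} as $\uu_t=\FF(\uu)$, with $\uu=(W,Q)$. Off the real line, $\bar f(\alpha)$ stands for $\overline{f(\bar\alpha)}$. The identities
\begin{equation}\label{refl}
M=\bar M+\bar RY-R\bar Y,\qquad K=-\bar K+R\bar R
\end{equation}
continue $M$ and $K$ to any part of the upper half plane to which $Y$ and $R$ continue.

\subsection{Non-uniqueness Result}

Let $\mathcal H^s=H^{s+\frac12}\times H^{s+\frac12}\times H^s\times H^s$ be the space for $(\eta,\psi,V,B)$.

\begin{thm}\label{main}
Let $1<s_0<\frac98$ and $\varepsilon>0$. There exist initial data $(\eta_0,\psi_0)$, and a family of solutions of \eqref{euler} on $[0,1]\times\R$ with these data, such that:
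\begin{enumerate}
\item Each solution belongs to $C([0,1];\mathcal H^s)$ for all $s<\frac98$, and has norm at most $\varepsilon$ when $s=s_0$.
\item For all $0<\delta<\frac14$, $\eta$ is bounded in $C^{\frac54-\delta}$ and $(V,B)$ is bounded in $C^{\frac34-\delta}$.
\item Each solution is the limit in $C([0,1];\mathcal H^s)$, for all $s<\frac98$, of smooth solutions.
\item For every $T\in(0,1]$, the family contains a continuum of solutions which are pairwise distinct on $[0,T]$.
\end{enumerate}
\end{thm}

\begin{rem}
We add some comments on the statement.
\begin{itemize}
\item In \cite{AIT} and \cite{IPT}, rough solutions are unique as limits of smooth ones. By (3), even this form of uniqueness fails. Thus for $s<\frac98$ the flow map has no continuous extension to any ball about the origin in $\mathcal H^s$, even with values in distributions. Our solutions conserve energy and satisfy the Taylor sign condition, since the smooth approximations do so uniformly \cite{Wu97}.
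\item The estimates of \cite{AIT} are controlled by the $L^2_t$ norm of a quantity at the level $\eta\in C^{\frac54}$, $(V,B)\in C^{\frac34}$. By (2), uniqueness fails at every lower H\"older exponent.
\item The value $\frac98$ is what one obtains by subtracting the full Strichartz gain $\frac18$ from the threshold $\frac54$. An improvement of \cite{AIT} by Strichartz estimates is announced there, and we expect $\frac98$ to be sharp. We do not prove well-posedness for $\frac98\le s<\frac54$.
\item The solutions are real analytic in $x$. Their roughness comes from packets which are placed farther and farther away, so the construction does not apply to the periodic problem.
\end{itemize}
\end{rem}

\subsection{Outline of the Argument}

A packet with frequency $\lambda$ and slope $h$ is subject to the instability of Benjamin--Feir \cite{BF} once it is somewhat longer than $h^{-1}$ wavelengths. The growth rate is $h^2\lambda^{\frac12}$, and the $\mathcal H^s$ norm of such a packet is about $\lambda^{s-1}h^{\frac12}$. When $s<\frac98$, a small packet can therefore have an arbitrarily large growth rate. This alone does not contradict uniqueness. We show that when one packet breaks up, the change in its potential energy modulates the effective gravity at a distant packet of lower frequency, and that this makes the second packet break up. The sum of the delays along an infinite chain is finite.

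In Section \ref{s:loc} we decompose solutions into packets, and reduce Theorem \ref{main} to a statement on finite chains, Theorem \ref{chain}. In Section \ref{s:long} and Appendix \ref{s:hol} we control each packet far beyond its instability time, uniformly in the length of the chain. In Section \ref{s:far} we compute the field of a distant packet. In Section \ref{s:nls} we study the nonlinear Schr\"odinger (NLS) equation for the envelopes. In Section \ref{s:proof} we choose the data by a fixed point argument and propagate the break-up down the chain.

Several ingredients have a long history. The NLS approximation is due to Zakharov \cite{Zak}, and was justified in \cite{TW} and \cite{IT}. The instability of Stokes waves in deep water was proved at the linear level in \cite{NS}, \cite{BMV}, and at the nonlinear level by Chen--Su \cite{CS}. The idea that errors can descend from infinite frequency in finite time is due to Lorenz \cite{Lor}. Instabilities and frequency cascades were used to prove non-uniqueness for other fluid equations in \cite{Vis} and \cite{CP}. The coupling in Section \ref{s:far} is a form of the microseism mechanism of Longuet-Higgins \cite{LH}. Appendix \ref{s:hol} uses the local character of the equations outside the fluid, as in Tanveer \cite{Tan}, and a contour modelled on the coordinates of Wu \cite{Wu09}.

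\section{Spatial Localization}\label{s:loc}

\subsection{Scales}

Fix $\nu=\frac1{100}$ and $\kappa=\frac\nu{20}$. We will choose large integers $b$, $N$, $j_0$, in this order. For $j\ge j_0$ set
$$\gamma_j=\exp(b^j),\quad\lambda_j=\exp(b^{2j}),\quad x_j=\exp(b^{3j}),\quad L_j=\gamma_j^{100},\quad h_j=(2\gamma_j)^{\frac12}\lambda_j^{-\frac14}.$$
The $j$-th packet has growth rate $\gamma_j$, frequency $\lambda_j$, position $x_j$ and slope $h_j$. For every fixed $A$ and large $j$,
\begin{equation}\label{hier}
(\log x_{j+1})^A\ll\gamma_{j-1},\qquad \gamma_{j+1}^A\ll\lambda_j,\qquad\lambda_{j+1}^A\ll x_j.
\end{equation}
We drop the index $j$ when it is fixed. Exponents called $C$ are independent of $b$ and $N$. No constant depends on $j$ or on the number of packets. We write $f\les g$, or $f=\tO(g)$, if $|f|\le C_\varepsilon h^{-\varepsilon}g$ for every $\varepsilon>0$. Thus powers of $L$ are $\tO(1)$, and negative powers of $x_j$ are $O(h^\infty)$.

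To work in \emph{level $j$ units} means to apply the symmetry
$$(W,Q)\mapsto(\lambda W,\lambda^{\frac32}Q)(\lambda^{-\frac12}t,\,x_j+\lambda^{-1}\alpha).$$
The time interval then has length $\lambda^{\frac12}=2\gamma h^{-2}$. In these units we use the norms
$$\|\uu\|_{y,k}=\|\langle D\rangle^ke^{y|D|}(W,|D|^{\frac12}Q)\|_{L^2},$$
and we define the \emph{envelope} $U$ of a function $p$ by
$$p=he^{i(t-\alpha)}U(\tau,X),\qquad\tau=\tfrac12h^2t,\qquad X=2h(\alpha-\tfrac t2).$$
The slow time $\tau\in[0,\gamma]$ is $\gamma$ times the original time. Note that $\|p\|_{L^2}\approx h^{\frac12}\|U\|_{L^2}$ and $\|\hat p\|_{L^1}\lesssim h\|U\|_{H^1}$.

\subsection{Normal Form}\label{s:nf}

Following \cite{HIT}, set
$$\tilde W=W-2P[\Re W\,W_\alpha],\quad\tilde Q=Q-2P[\Re W\,Q_\alpha],\quad\tilde u_\pm=\tfrac12(\tilde W\pm|D|^{\frac12}\tilde Q).$$
Substituting in \eqref{ww}, the quadratic terms cancel, and the linear part of the equation for $\tilde u=(\tilde u_+,\tilde u_-)$ is $\LL=\operatorname{diag}(i|D|^{\frac12},-i|D|^{\frac12})$.

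We need the cubic terms when $W=Q=p$ is a multiple of $e^{-i\alpha}$. Then $R=Y$ and $M=0$, so there are none in the equation for $\tilde W$. In the equation for $\tilde Q$, the cubic part of $Q_t$ contributes $ip^3-i|p|^2p$ and the correction contributes $2ip^3+2i|p|^2p$. Hence the cubic term in $\D_t\tilde u_\pm$ is $\pm\frac i2(|p|^2p+3p^3)$. The cubic symbols are Lipschitz at this point, since each bilinear expression on which $P$ acts near frequency zero has a symbol which vanishes there or is differentiated.

Consider the cubic interactions whose three inputs belong to $\tilde u_+$ and have frequency in $|\xi+1|\le\frac1{10}$. Apart from $\tilde u_+\overline{\tilde u_+}\tilde u_+\to\tilde u_+$, their phases are bounded away from zero. Dividing by these phases, we remove them with a bounded trilinear correction $u=\tilde u-\mathcal C(\tilde u)$. On the plane wave above, the first harmonic of $\mathcal C_-$ is $-\frac14|p|^2p$. We arrive at
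\begin{equation}\label{nf}
u_t=\LL u+\NN_3(u)+\NN_4(u)+\NN_{\ge5}.
\end{equation}
Here $\NN_3$ and $\NN_4$ are multilinear in $u,\bar u$ with symbols of polynomial growth, and $\NN_{\ge5}$ is of order five, with a fixed loss of derivatives. There is no singularity at frequency zero, since $Q$ occurs in nonlinear terms only through $Q_\alpha$. The norms $\|u\|_{y,k}$ are defined as above, without the factor $|D|^{\frac12}$.

For $0\le l\le l_*+1$, where $l_*=5/\kappa$, let $\Pi_l$ be the projection onto the $+$ component and the band $|\xi+1|\le4^lh^{1-\nu}$. By construction,
\begin{equation}\label{band}
(1-\Pi_{l+1})\NN_3(\Pi_lu)=0,
\end{equation}
and on these bands $\NN_3$ is of type $u_+\bar u_+u_+$ with symbol $\frac i2+O(h^{1-\nu})$. We set $p=\Pi_{l_*+1}u$, and call the envelope $U$ of $p$ the envelope of $\uu$.

\subsection{Wave Packet Data}

Call $\theta=\theta(X)$ \emph{admissible} if $\|\theta\|_{H^{300}}\lesssim L^{\frac12}$ and $\|\langle X/L\rangle^k\theta\|_{L^2}\lesssim_kL^{\frac12}$ for all $k$. The constants are fixed large enough to include the set $\Theta$ of Section \ref{s:nls} and its multiples by factors in $[1,2]$. Let $\theta^\flat$ be a smooth truncation of $\theta$ to frequencies at most $\frac12h^{-\nu}$. Put $p_0=he^{-i\alpha}\theta^\flat(2h\alpha)$ and $q_0=|D|^{-\frac12}p_0$. In level $j$ units, define
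\begin{equation}\label{data}
\uu_j(0)=\mathcal T\big(p_0+(p_0+\bar p_0)\D_\alpha p_0,\ q_0+(p_0+\bar p_0)\D_\alpha q_0\big),
\end{equation}
where
$$\mathcal Tg(\alpha)=\frac1{2\pi i}\int_{3i-h^{-3}}^{3i+h^{-3}}g(\beta)\Big(\frac1{\alpha-\beta}-\frac1{\alpha-ih^{-3}}\Big)d\beta.$$
The functions $g$ in \eqref{data} are entire, decay rapidly at scale $L/h$, and have integral $\tO(h)$. Hence $\mathcal Tg-Pg=\tO(h^{\frac52})$ in the norms with $y=\frac52$, and
\begin{equation}\label{data2}
\|u(0)-(p_0,0)\|_{2,k}\les h^{\frac52}.
\end{equation}
In the original units, $\uu_j(0)$ is holomorphic for $|\alpha-x_j|\ge\frac12$ and is $O(|\alpha-x_j|^{-2})$ there.

\subsection{Finite Chains}

Our first statement gives uniform bounds for all finite sums of packets. Below, $r$ is an absolute constant.

\begin{prop}\label{apriori}
Let $\theta_{j_0},\dots,\theta_n$ be admissible. Then \eqref{ww} has a smooth solution on $[0,1]$ with data $\sum_j\uu_j(0)$, which depends continuously on the $\theta_j\in H^1$. It has the form $\uu=\sum_j\uu_j$, where:
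\begin{enumerate}
\item $\uu_j$ is holomorphic off a compact subset of $\{|\alpha-x_j|\le r-2,\ \Im\alpha>\lambda_j^{-1}\}$, and $|\uu_j|\lesssim|\alpha-x_j|^{-1}$ for $|\alpha-x_j|\ge r-1$.
\item In level $j$ units, $\D_t\uu_j=\FF(\uu_j)+\ff_j$. If $u,p,U$ are associated with $\uu_j$, then for all $k$
$$\|\ff_j\|_{1,k}\lesssim_kx_j^{-\frac9{10}},\qquad\|\uu_j\|_{1,k}\les h^{\frac12},\qquad\|u-p\|_{1,k}\les h^{\frac32+\kappa}.$$
\item The envelope $U=U_j$ solves
\begin{equation}\label{nls}
U_\tau=iU_{XX}+i|U|^2U+E,\qquad0\le\tau\le\gamma,
\end{equation}
with $\|E\|_{H^{10}}\le h^{\frac12}$ and $\|U(0)-\theta_j\|_{H^{10}}\le h$. Moreover,
$$\|U\|_{L^2}\lesssim L^{\frac12},\qquad\|U\|_{H^1}\le L^2,\qquad\|U\|_{H^{10}}\le L^C.$$
\end{enumerate}
\end{prop}

The second statement says that a minute change in the last packet breaks up every packet in the chain. Let $t_j=3\gamma_j^{-1}\log x_{j+1}$, so that $t_j\to0$.

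\begin{thm}\label{chain}
There is $c_0>0$ such that for each $n\ge j_0$ there are admissible $\theta_{j_0},\dots,\theta_n$ with the following property. For $\vartheta\in[0,1]$, let $\uu^\vartheta$ be the solution obtained on replacing $\theta_n$ by $(1+\vartheta x_{n+1}^{-2})\theta_n$. Then for every $j_0\le j\le n$, with $t$ the original time,
$$\max_{t\le1}\|\D_XU_j^0\|_{L^2}\lesssim\gamma_jL_j^{-\frac12},\qquad\max_{t\le t_j}\|\D_XU_j^1\|_{L^2}\ge c_0.$$
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
Undoing the scaling in Proposition \ref{apriori}, we have for $1<s<\frac98$ and $0<\delta<\frac14$
$$\|W_j\|_{H^{s+\frac12}}+\|Q_j\|_{H^{s+1}}\les\lambda_j^{s-\frac98},\qquad\|W_j\|_{C^{\frac54-\delta}}+\|Q_j\|_{C^{\frac74-\delta}}\les\lambda_j^{-\delta}.$$
The $L^2$ norm of $Q_j$ is estimated here by integrating its equation in time. The function $R(\uu_j)$ obeys the same bounds as $\D_\alpha Q_j$. By \eqref{force} below, $R(\uu)$ is the sum of the $R(\uu_j)$ up to summable errors $O(x_j^{-\frac12})$. All these series converge uniformly in $n$, and for $s=s_0$ the sum is small when $j_0$ is large.

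For fixed $j$, the components $\uu_j$ are bounded in $C^1([0,1];H^k)$ for all $k$, and decay uniformly in space. Hence the set of all the solutions in Proposition \ref{apriori} is precompact in the above norms. The map $\alpha\mapsto\alpha+\Re W$ is close to the identity in $H^{s+\frac12}$, with $s+\frac12>\frac32$. The passage to $(\eta,\psi,V,B)\in\mathcal H^s$ is therefore continuous, and limits solve \eqref{euler}.

Choose a sequence $n\to\infty$ along which the data $\uu^0(0)$ of Theorem \ref{chain} converge. The data $\uu^\vartheta(0)$ have the same limit, uniformly in $\vartheta$. Let our family consist of all limits of solutions $\uu^{\vartheta_n}$ along subsequences. Then (1), (2) and (3) hold.

Given $T$, fix $j$ with $t_j\le T$, and consider the quantity $\max_{t\le T}\|\D_XU_j\|_{L^2}$. By Theorem \ref{chain} and continuity in $\vartheta$, for each $n\ge j$ it takes every value in $[c_0/2,c_0]$. It passes to the limit, so each such value is attained within our family. Finally, it depends only on the limit solution on $[0,T]$. Indeed $(\eta,\psi)$ determines $\uu$, and $\uu_j$ is the part of $\uu$ which is singular near $x_j$. This proves (4).
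\end{proof}

\section{Long Time Bounds}\label{s:long}

In this section we prove Proposition \ref{apriori} by a continuity argument.

\subsection{Bootstrap Assumptions}

Let $C_0$ be a large absolute constant, let $r=C_0+3$, and set
$$\mathcal O_t=\{\alpha:|\alpha-x_j|>1+C_0t\text{ for }j_0\le j\le n\}.$$
We consider solutions holomorphic near $\overline{\mathcal O_t}$ and near the closed lower half plane, and vanishing at infinity. A function $G$ built from such a solution and its conjugate splits uniquely as $G=\sum_j[G]_j$, where $[G]_j$ is singular only in the $j$-th disc and vanishes at infinity. This splitting is given by Cauchy integrals, and it commutes with $P$, with conjugation and with derivatives. We set $\uu_j=[\uu]_j$.

In the physical variable $z=Z(t,\alpha)$, define $\omega$ and $f$ by $\omega\circ Z=W$ and $f\circ Z=Q$. In level $j$ units, put
$$y(t)=2-\lambda^{-\frac12}t,\qquad\zeta(t,\beta)=\beta-\bar W_j(\beta)+\bar W_j(\beta)\,\D_\beta\bar W_j(\beta),\qquad(\Omega,\Psi)=(\omega,f)\circ\zeta.$$
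Let $\mathcal R_t$ be the rectangle $|\Re\beta|\le\lambda x_j/8$, $\frac12\le\Im\beta\le y(t)+h^{\frac34}$. Let $\chi(\Re\beta)$ be a cutoff adapted to its width and equal to $1$ on its middle half. Our assumptions, for all $j$, are the following.
\begin{itemize}
\item[(B1)] $\|(Y,R)\|_{C^{1/10}(\mathcal O_t)}\le\frac1{10}$ in the original units.
\item[(B2)] $(\Omega,\Psi)$ is holomorphic near $\mathcal R_t$, and $\|\chi\Omega\|_{H^{10}}+\|\chi\Psi_\beta\|_{H^{19/2}}\le h^{\frac13}$ on each horizontal line of $\mathcal R_t$.
\item[(B3)] $\|\uu_j-(p,p)\|_{y(t),4}\le h^{\frac43}$ and $\|U\|_{H^1}\le L^2$.
\end{itemize}
They hold at $t=0$ with room to spare.

By (B1), (B3) and \eqref{refl}, the functions $Y,R,M,K$ are bounded on $\mathcal O_t$. So the $k$-th part of each of them, and of $\uu$, is $O(|\alpha-x_k|^{-1})$ away from the $k$-th disc. On $|\alpha-x_j|\le x_j/4$, the parts with $k\ne j$ are thus holomorphic with sum $O(j/x_j)$. We now compare $G(\uu)$ with $G(\uu_j)$ near $x_j$, first for $G=Y,R$, then for $G=M,K$, and then for $G=\FF$. For the nonlocal terms we use
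$$Pg=P[g]_j+\sum_{k\ne j}[Pg]_k.$$
A Sobolev norm of $[g]_j$ on a horizontal line is bounded by the same norm of $g$ inside $|\alpha-x_j|\le r+1$ and by the supremum of $g$ on $r-1\le|\alpha-x_j|\le r+1$, with a loss $\lambda^C$. Every term in the comparison has a factor coming from the other discs. The product and Moser estimates therefore give
\begin{equation}\label{force}
\big\|\langle D\rangle^ke^{y(t)|D|}\big([G(\uu)]_j-G(\uu_j)\big)\big\|_{L^2}\lesssim_kx_j^{-\frac9{10}}(1+\|\uu_j\|_{y(t),k+1})
\end{equation}
for each of these $G$. This applies in particular to $\ff_j=[\FF(\uu)]_j-\FF(\uu_j)$.

The next proposition is proved in Appendix \ref{s:hol}.

\begin{prop}\label{hol}
Assume {\rm(B1)--(B3)} on $[0,t_*)$. Then {\rm(B1)} and {\rm(B2)} hold with half their constants, and
\begin{equation}\label{high}
\|\uu_j\|_{y(t),k}\les h^{\frac12}\qquad\text{for every }k.
\end{equation}
Moreover, the solution continues past $t_*$, and stays holomorphic near the closed regions in {\rm(B1)} and {\rm(B2)}.
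\end{prop}

It remains to improve (B3). By \eqref{high}, frequencies above $h^{-\varepsilon}$ contribute $O(h^\infty)$ for every $\varepsilon>0$. So we may regard the symbols in \eqref{nf} as $\tO(1)$. The forcing $\ff_j$ is $O(h^\infty)$. For the rest of the section, $L^2$ norms and $L^1$ norms of Fourier transforms carry the weight $e^{y(t)|\xi|}$. This weight is submultiplicative and decreases in time, so it does not affect Young's inequality or Duhamel's formula.

\subsection{Transversal Interactions}

Let $p_c$, the \emph{core} of $u$, be the part of $u_+$ with $|\xi+1|\le h^{1-\nu/10}$. By (B3) and \eqref{nf},
\begin{equation}\label{core}
\|\hat u\|_{L^1}\les h,\quad\|\widehat{u-p_c}\|_{L^1}\les h^{1+\kappa},\quad\|p_c\|_{L^2}\les h^{\frac12},\quad\|((\D_t-\LL)p_c)^\wedge\|_{L^1}\les h^3.
\end{equation}

\begin{lem}\label{trans}
Let $\ell\in\{2,3\}$. Let $\mathcal M$ be an $(\ell+1)$-linear operator with bounded symbol, acting on its arguments or their conjugates. If $p^1,\dots,p^\ell$ are cores satisfying \eqref{core}, then for $t\les h^{-2}$
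$$\Big\|(1-\Pi_0)\int_0^te^{(t-t')\LL}\mathcal M(p^1,\dots,p^\ell,w)\,dt'\Big\|_{L^2}\les h^{\ell-2+\kappa}\sup_{[0,t]}\big(\|w\|_{L^2}+h^{-2}\|w_t-\LL w\|_{L^2}\big).$$
The same holds without the exponential weight.
\end{lem}

\begin{proof}
Let $\xi$ be the output frequency, $\xi'$ the frequency of $w$, and $\Phi$ the phase of the interaction. Set $\Gamma=h^{2-\nu/2}$. Where $|\Phi|>\Gamma$ we integrate by parts in time. By \eqref{core} this gives the factor $\Gamma^{-1}h^\ell=h^{\ell-2+\nu/2}$.

On the support of a core, $|\xi_i|^{\frac12}=\frac12-\frac12\xi_i+O(h^{2-\nu/5})$. Since $\xi$ is a signed sum of $\xi'$ and the $\xi_i$, we obtain
$$\Phi=\pm|\xi|^{\frac12}+\tfrac12\xi+\Phi_1(\xi')+O(\Gamma)$$
for some function $\Phi_1$. Off the range of $\Pi_0$, the function $\pm|\xi|^{\frac12}+\frac12\xi$ has at most two intervals of monotonicity in $\xi<0$, and its derivative has size at least $ch^{1-\nu}$. So for fixed $\xi'$, the condition $|\Phi|\le\Gamma$ confines $\xi$ to a set of measure $O(h^{1+\nu/2})$. For fixed $\xi$, the frequency $\xi'$ lies in a set of measure $O(h^{1-\nu/10})$. The kernel acting on $\hat w$ is bounded by the convolution of the $|\hat p^i|$ or their reflections, which is $\tO(h^{\ell-1})$. By Schur's test this part of the operator has norm $\tO(h^{\ell+\nu/5})$. Integrating in time completes the proof.
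\end{proof}

\subsection{The Envelope Equation}

Let $w_l=(1-\Pi_l)u$, and let $\|w_l\|$ denote its $L^\infty_tL^2$ norm. By \eqref{band},
$$\|(\D_t-\LL)w_l\|\les h^2\|w_{l-1}\|+h^{\frac72}.$$
Again by \eqref{band}, $(1-\Pi_{l+1})\NN_3(u)$ is a sum of terms with one factor $w_l$. We replace the other two factors by $p_c$, at a cost $\tO(h^{2+\kappa}\|w_l\|)$. Likewise we replace $\NN_4(u)$ by $\NN_4(p_c,p_c,p_c,u)$, at a cost $\tO(h^{\frac72+\kappa})$. The term $\NN_{\ge5}$ is $\tO(h^{\frac92})$. Then Duhamel's formula, \eqref{data2} and Lemma \ref{trans} yield
$$\|w_{l+1}\|\les h^\kappa\|w_{l-1}\|+h^{\frac32+\kappa}.$$
Starting from $\|w_0\|\les h^{\frac12}$, we conclude that
\begin{equation}\label{off}
\|w_{l_*}\|\les h^{\frac32+\kappa}.
\end{equation}
By \eqref{high}, the same bound holds with any number of derivatives. As $\uu_j$ and $u$ are related by a quadratic correction, it follows that $\|\uu_j-(p,p)\|_{y(t),4}\les h^{\frac32-\nu}$.

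Next apply $\Pi_{l_*+1}$ to \eqref{nf}. By \eqref{off} we may replace $u$ by $\Pi_{l_*}u$ in $\NN_3$, drop the outer projection, and replace the symbol by $\frac i2$. The error is $\tO(h^{\frac72-\nu})$ in $L^2$. Using also
$$|{-1}+k|^{\frac12}=1-\tfrac12k-\tfrac18k^2+O(k^3),$$
we obtain \eqref{nls} with $\|E\|_{L^2}\les h^{1-3\nu}$. The spectrum of $E$ has size $O(h^{-\nu})$, so $\|E\|_{H^{10}}\le h^{\frac12}$. The bound for $U(0)-\theta_j$ follows from \eqref{data2}.

For each $k$, the cubic NLS has a conserved quantity of the form $\|\D^kU\|_{L^2}^2$ plus integrals of monomials of degree at least four, in which the number of factors plus the number of derivatives is $2k+2$ \cite{ZS}. By the Gagliardo--Nirenberg inequality, it controls $\|U\|_{H^k}^2$ up to a power of the mass. For $k\le10$, the error $E$ changes these quantities by $\tO(h^{\frac12})$ as long as $\|U\|_{H^{10}}\les1$. Hence
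$$\|U\|_{L^2}\lesssim L^{\frac12},\qquad\|U\|_{H^1}\lesssim L^{\frac32},\qquad\|U\|_{H^{10}}\le L^C.$$
This improves (B3) and closes the continuity argument. Continuous dependence follows from the uniform bounds, by compactness and the uniqueness of smooth solutions \cite{Wu97}, \cite{HIT}. Proposition \ref{apriori} is proved.

\section{The Far Field}\label{s:far}

\subsection{Change of Variables}

Fix $j<n$ and let $d=x_{j+1}$. We show that the packets $k>j$ act on the others only through the strength of gravity. Write $\GG(\uu)=(0,iW)$, so that $\FF+(g-1)\GG$ is the water wave vector field with gravity $g$. We use the original units.

\begin{prop}\label{far}
There are real functions $J(t)=1+O(d^{-2})$ and $\varsigma(t)=O(d^{-1})$, and a complex function $\cc(t)=O(d^{-2})$, with $J(0)=1$ and $\varsigma(0)=\cc(0)=0$, such that
$$\vv(t,J\alpha-\varsigma)=\sum_{k\le j}(W_k,\,Q_k-\cc W_k)(t,\alpha)$$
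solves $\vv_t=\FF(\vv)+(g-1)\GG(\vv)+O(d^{-\frac52})$, where
\begin{equation}\label{g}
g-1=\frac1{2\pi d^2}\Big(\|R(\uu_{j+1})\|_{L^2}^2-\|W_{j+1}\|^2_{\dot H^{1/2}}+\|W_{j+1}(0)\|^2_{\dot H^{1/2}}\Big).
\end{equation}
The $k$-th part of the error is measured in the norms $\|\cdot\|_{\frac34,l}$ at level $k$, and uniformly on $|\alpha-x_k|\ge r-\frac12$.
\end{prop}

\begin{proof}
Write $G^e=\sum_{k>j}[G]_k$. In this proof $\equiv$ denotes equality up to $O(d^{-2.8})$, on the disc $|\alpha|\le3x_j$ for regular parts and in the stated norms for singular parts. Inside the circle $|\alpha|=d/2$, $G^e$ is the Cauchy integral of $G$ over that circle. On the circle we have $M,K=O(j/d)$ and $Y,R,W_\alpha,Q_\alpha=O(j/d^2)$. Hence
$$(W_\alpha M)^e\equiv(FQ_\alpha)^e\equiv Q^e_{\alpha\alpha}\equiv0.$$
By \eqref{refl}, also $M^e\equiv\mu_0+\mu_1\alpha$ with $\mu_0,\mu_1$ real. The regular part of \eqref{ww} now gives
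$$\D_tW^e_\alpha\equiv-\mu_1,\qquad\D_tQ^e_\alpha\equiv iW^e_\alpha-K^e_\alpha.$$
Both $W_\alpha^e$ and $Q_\alpha^e$ are $O(d^{-3})$ at $t=0$. Thus $W^e_\alpha\equiv J-1$ and $Q^e_\alpha\equiv\cc$, where
$$\dot J=-\mu_1,\qquad\dot\cc=i(J-1)-K^e_\alpha(0).$$

To compute these, use \eqref{force} and the leading Laurent coefficients of $[M]_{j+1}$ and $[K]_{j+1}$. With all quantities now belonging to $\uu_{j+1}$,
$$\mu_1\equiv-\frac1{\pi d^2}\int\Im M\,d\alpha,\qquad K^e_\alpha(0)\equiv-\frac{\|R\|_{L^2}^2}{2\pi id^2}.$$
For solutions of \eqref{ww} we have $\Im(W_t\bar Z_\alpha)=-\Im Q_\alpha$ and $W_t=-Q_\alpha-Z_\alpha M$. Therefore
$$\frac d{dt}\|W\|_{\dot H^{1/2}}^2=2\int\Im(W_t\bar W_\alpha)=2\int\Im(Z_\alpha M)=2\int\Im M.$$
For $\uu_{j+1}$ this holds up to $O(d^{-0.85})$. It follows that $1+i\dot\cc\equiv g$.

We turn to the singular part. Let $(\hat W,\hat Q)=\vv$. Let $\hat Y,\hat R,\hat F,\hat K$ be computed from $\vv$ in the variable $\alpha'=J\alpha-\varsigma$. Then
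$$Z_\alpha\equiv J(1+\hat W_{\alpha'}),\qquad1-Y\equiv J^{-1}(1-\hat Y),\qquad R\equiv\cc+\hat R,\qquad Q_\alpha-\cc Z_\alpha\equiv\hat Q_\alpha.$$
Since $F=P[R(1-\bar Y)-\bar R(1-Y)]$, we find
$$F\equiv J^{-1}(\hat F+\bar\cc\hat Y)+\cc+\mu_0+\mu_1\alpha,\qquad\sum_{k\le j}[K]_k\equiv\hat K+\bar\cc\hat R.$$
Insert this in \eqref{ww}, and use $\hat Y(1+\hat W_{\alpha'})=\hat W_{\alpha'}$ and $\hat Y\hat Q_{\alpha'}+\hat R=\hat Q_{\alpha'}$. With $\D_t'=\D_t+(2\Re\cc+\mu_0+\mu_1\alpha)\D_\alpha$, the singular parts satisfy
$$\D_t'\hat W\equiv-\hat F(1+\hat W_{\alpha'}),\qquad\D_t'\hat Q\equiv(i-\dot\cc)\hat W-\hat F\hat Q_{\alpha'}-\hat K.$$
Choose $\dot\varsigma=2\Re\cc+\mu_0$. Then $\D_t'\alpha'\equiv0$, and the proposition follows.
\end{proof}

\subsection{Potential Energy}

The kinetic and potential energies are
$$E_{kin}=\tfrac14\|Q\|_{\dot H^{1/2}}^2,\qquad E_{pot}=\tfrac12\int(\Im W)^2(1+\Re W_\alpha)\,d\alpha,$$
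and their sum is conserved by \eqref{ww}. From $\Im(W_t\bar Z_\alpha)=-\Im Q_\alpha$ we get $\dot E_{pot}=-\frac12\Re\int\bar WQ_\alpha$. Differentiating again,
\begin{equation}\label{micro}
\ddot E_{pot}=\tfrac12\Re\int(\bar F-F)\bar Z_\alpha Q_\alpha+\bar W_\alpha(iW-K)\,d\alpha=\tfrac12\big(\|R\|_{L^2}^2-\|W\|_{\dot H^{1/2}}^2\big).
\end{equation}
Here we used $(\bar F-F)\bar Z_\alpha Q_\alpha=(\bar Q_\alpha-Q_\alpha)R$ and $\int\bar W_\alpha K=\int\bar W_\alpha|R|^2$. So the variable part of \eqref{g} is $\ddot E_{pot}/(\pi d^2)$. We next express $E_{pot}$ through the envelope.

\begin{lem}\label{pot}
In level $j$ units, the potential energy of $\uu_j$ is
$$E_{pot}=E_0-\tfrac1{16}h^3\|U_X\|_{L^2}^2+\mathsf e,\qquad\Big|\int_0^\tau\mathsf e\,d\tau'\Big|\les h^{3+\kappa}.$$
The constant $E_0$ is $\frac12(E_{kin}+E_{pot})+\frac1{16}h^3\int(|U_X|^2-\frac12|U|^4)$, evaluated at $t=0$.
\end{lem}

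\begin{proof}
We compute modulo $\tO(h^{3+\kappa})$, using Proposition \ref{apriori}(2). First, by the value of $\mathcal C_-$,
$$\|\tilde Q\|_{\dot H^{1/2}}^2-\|\tilde W\|_{L^2}^2=-4\Re\langle\tilde u_+,\tilde u_-\rangle=\int|p|^4-4\Re\langle p,u_-\rangle.$$
Next, both $W-\tilde W$ and $Q-\tilde Q$ equal $-ip^2-iP|p|^2$ to leading order. Near frequency $-1$ they are cubic and agree up to $\tO(h^{\frac52+\kappa})$, so their pairings with $p$ cancel in the difference of the two norms. The second harmonic contributes $(2-1)\int|p|^4$, and the mean contributes $-\frac12\int|p|^4$. Thus
$$\|Q\|_{\dot H^{1/2}}^2-\|W\|_{L^2}^2=\tfrac32\int|p|^4-4\Re\langle p,u_-\rangle.$$
In the cubic part of $E_{pot}$ we insert
$$\Im W\approx\Im p-\Re p^2-\tfrac12|p|^2,\qquad\Re W_\alpha\approx\Im p-2\Re p^2.$$
The oscillating terms have no spectrum at zero, and what remains is $\frac14\int|p|^4$. Since the quadratic part of $E_{pot}$ is $\frac14\|W\|_{L^2}^2$, we obtain
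$$E_{kin}-E_{pot}=\tfrac18\int|p|^4-\Re\langle p,u_-\rangle.$$

By \eqref{nf} and \eqref{band}, $\frac d{dt}\langle|D|^{-\frac12}p,u_-\rangle=2i\langle p,u_-\rangle+\tO(h^4)$. The quantity being differentiated is $\tO(h^2)$, so $\int_0^\tau\langle p,u_-\rangle\,d\tau'=\tO(h^4)$. Finally $\int|p|^4\,d\alpha=\frac12h^3\int|U|^4\,dX$. The lemma follows because $E_{kin}+E_{pot}$ is constant up to $O(h^\infty)$, and $\int(|U_X|^2-\frac12|U|^4)$ is constant up to $\tO(h^{\frac12})$.
\end{proof}

\section{Estimates for the Envelope Equation}\label{s:nls}

This section concerns only \eqref{nls}, on the interval $0\le\tau\le\gamma$. Set $\epsilon=L^{-N}$.

\subsection{An Approximate Solution}

Fix $A\in C_c^\infty(-2,2)$ with $0\le A\le1$ and $A=1$ on $[-1,1]$. Let $\rho=A^2(X/L)$. We look for an approximate solution of NLS of the form
$$U_0=e^{i\rho\tau}\sum_{k\le2N}L^{-2k}A_k(\tau,X/L),\qquad A_0=A,\qquad A_k(0)=0\ \ (k\ge1).$$
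Matching powers of $L^{-2}$ gives $\D_\tau A_k-i\rho(A_k+\bar A_k)=S_k$, where $S_k$ depends on $A_0,\dots,A_{k-1}$. The operator $z\mapsto i\rho(z+\bar z)$ has square zero. By induction, for $k\ge1$ the function $A_k$ is a polynomial in $\tau$ of degree at most $6k-2$, supported in $L\le|X|\le2L$. So $U_0=e^{i\tau}$ for $|X|\le L$, and the residual is $O(\epsilon^2)$ in $H^1$.

Perturbations $e^{i\tau}w$ of $e^{i\tau}$ obey the linearized equation
\begin{equation}\label{lin}
w_\tau=iw_{XX}+i(w+\bar w).
\end{equation}
At frequency $k$, the growth rates are $\pm\sigma$, where $\sigma=|k|\sqrt{2-k^2}$. Fix a real even $\varphi$ with $\|\varphi\|_{L^2}=1$, whose Fourier transform is a smooth bump adapted to $||k|-1|\le L^{-\frac12}$. On this set $1-CL^{-1}\le\sigma\le1$, so $e^{\sigma\tau}\approx e^\tau$. Let $\phi=\phi_1+i\phi_2$ be the decaying solution of \eqref{lin} given by
$$\hat\phi_1=e^{-\sigma\tau}\hat\varphi,\qquad\hat\phi_2=-\sigma k^{-2}\hat\phi_1.$$
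It is $O(L^{-\infty})$ for $|X|\ge L$. Hence
$$U^*=U_0+\epsilon e^{i\tau}\phi$$
solves NLS up to $O(\epsilon^2)$ in $H^1$. It satisfies $\|U^*\|_{L^\infty}\le1+L^{-1}$ and $\|U^*_X\|_{L^2}\lesssim\gamma L^{-\frac12}$. The small term $\epsilon\phi$ is what will make the packet sensitive to a change of gravity. Define
$$\Theta=\{U^*(0)+\theta':\ \operatorname{supp}\theta'\subset[-3L,3L],\ \|\theta'\|_{H^{300}}\le1\}.$$
This set is convex, and compact in $H^1$.

\subsection{Shadowing}

Although $U^*$ is unstable, any small forcing can be compensated by a choice of data.

\begin{prop}\label{shadow}
If $\|E\|_{L^\infty H^1}\le h^{\frac13}$, then \eqref{nls} has a solution $\tilde U[E]$ with $\tilde U[E](0)\in\Theta$ and $\|\tilde U[E]-U^*\|_{L^\infty H^1}\le L\epsilon^2$. It depends continuously on $E\in L^2H^1$.
\end{prop}

\begin{proof}
Let $\mathcal Av=v_\tau-iv_{XX}-2i\rho v-i\rho e^{2i\rho\tau}\bar v$. This differs from the linearization at $U^*$ by coefficients which are $O(L^{-1})$ in $W^{1,\infty}$. We will construct a right inverse $G:L^2H^1\to CH^1$ of $\mathcal A$, with norm $O(\gamma^3)$, such that $Gg(0)$ is supported in $[-3L,3L]$ and is $O(\gamma^3\|g\|_{L^2H^1})$ in $H^{300}$. The proposition then follows from the contraction principle for $v=\tilde U-U^*$ in the ball of radius $L\epsilon^2$.

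Given $g$, solve $v'_\tau-iv'_{XX}-2i\rho v'=g$ with $v'(0)=0$. Put $v''=\frac12\rho e^{2i\rho\tau}\langle D\rangle^{-2}\bar v'$. The leading part of $\mathcal Av''$ is $i\rho e^{2i\rho\tau}\bar v'$. So $g'=g-\mathcal A(v'+v'')$ is supported in $|X|\le2L$, and $\|g'\|_{L^2H^2}\lesssim\gamma\|g\|_{L^2H^1}$.

Suppose for a moment that $\rho\in[0,1]$ is constant. After removing the phase $e^{i\rho\tau}$, the equation at frequency $k$ is a constant $2\times2$ system with eigenvalues $\pm|k|\sqrt{2\rho-k^2}$. If these are imaginary, or at most $\gamma^{-1}$ in size, we solve forward from $\tau=0$. Otherwise we solve the stable component forward from $0$ and the unstable component backward from $\gamma$. The spectral projections are then $O(\gamma)$. In both cases the Green's function is $O(\gamma)$. This gives a right inverse $G_\rho$, and $G_\rho g(0)$ has spectrum in $|k|\le2$.

Now take a partition $\sum\chi_l^2=1$ at scale $L^{\frac12}$, and let $\rho_l$ be a value of $\rho$ on the support of $\chi_l$. Set $v'''=\sum\chi_lG_{\rho_l}(\chi_lg')$. The commutators with $\chi_l$ and the freezing of coefficients give
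$$\|\mathcal A(v'+v''+v''')-g\|_{L^2H^1}\lesssim\gamma^4L^{-\frac12}\|g\|_{L^2H^1}.$$
A Neumann series produces $G$. Only $v'''$ contributes at $\tau=0$, which gives the stated support and smoothness.
\end{proof}

\subsection{Amplification}

The following proposition is the Benjamin--Feir instability in the form that we need. It is essential that the elementary $L^2$ bound for the linearized equation has exactly the growth rate of the unstable mode.

\begin{prop}\label{amplify}
There is $c_0>0$ such that the following holds whenever $N\ge C_1+10$. Let $\|U-U^*\|_{L^\infty H^1}\le2L\epsilon^2$. Let $m$ be a real function such that $\mm=\|m\|_{C^2[0,\gamma]}\le h$ and
\begin{equation}\label{signal}
\Big|\int_0^\gamma m(\tau)e^{-2\sigma\tau}\,d\tau\Big|\ge L^{-C_1}\mm\qquad\text{for all }\sigma\in[\tfrac12,1].
\end{equation}
Assume $\mm>0$ and $\tau_*:=\log\frac1{h\mm}\le\gamma$. Suppose that $v \in C H^1$ solves
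\begin{equation}\label{diff}
v_\tau=iv_{XX}+i|U+v|^2(U+v)-i|U|^2U-m'U+E'
\end{equation}
on $[0,\tau_*]$, where
$$\|E'(\tau)\|_{L^2}\le h^{\frac\kappa2}\big(\mm+\sup_{[0,\tau]}\|v\|_{L^2}\big),\qquad\|v(0)+m(0)U(0)\|_{L^2}\le h^{\frac\kappa2}\mm.$$
Then $\|\D_X(U+v)\|_{L^2}\ge2c_0$ at some time $\tau\le\tau_*$.
\end{prop}

\begin{proof}
We may assume $\|v_X\|_{L^2}\le1$ throughout, so that $\|v\|_{L^\infty}\lesssim\|v\|_{L^2}^{\frac12}$. We will write $v=v_0+v_1+v_2$, where $v_0$ and $v_1$ are the responses of $U_0$ and of $\epsilon e^{i\tau}\phi$ to the source.

Let $\mathsf b=-m-2i\int_0^\tau m$. As for $U_0$, we solve the linearization at $U_0$ with source $-m'U_0$ by a sum
$$v_0=e^{i\rho\tau}\sum_{k\le2N}L^{-2k}B_k(\tau,X/L),\qquad B_0=-mA-2i\rho A\int_0^\tau m,\qquad B_k(0)=0\ \ (k\ge1).$$
The $B_k$ are $O(\gamma^{6k+1}\mm)$, and for $k\ge1$ they are supported in $L\le|X|\le2L$. Thus $v_0=e^{i\tau}\mathsf b$ for $|X|\le L$, we have $\|v_0\|_{L^2}\le L\mm$, and the residual is $O(\epsilon^2\mm)$.

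At first order in $\epsilon$, the source in \eqref{lin} is $2i(\phi+\bar\phi)\mathsf b+2i\phi\bar{\mathsf b}-m'\phi$. A direct computation shows that the response is $\mathsf b\phi+w$, where
$$w_\tau=iw_{XX}+i(w+\bar w)-4im\phi_1,\qquad w(0)=0.$$
We set $v_1=\epsilon e^{i\tau}(\mathsf b\phi+w)$. Write $w=w_1+iw_2$. The stable coordinate $\hat w_1-k^2\sigma^{-1}\hat w_2$ is $O(\mm|\hat\varphi|)$. The unstable coordinate is
$$\hat w_1+k^2\sigma^{-1}\hat w_2=-4k^2\sigma^{-1}e^{\sigma\tau}\hat\varphi\int_0^\tau me^{-2\sigma\tau'}\,d\tau'.$$
Let $\kk$ be the $L^2$ norm of $\hat\varphi\int_0^\gamma me^{-2\sigma\tau'}d\tau'$. By \eqref{signal}, $L^{-C_1}\mm\lesssim\kk\lesssim\mm$. We have
\begin{equation}\label{v1}
\kk e^\tau\lesssim\epsilon^{-1}\|v_1\|_{L^2}+\gamma\mm,\qquad\epsilon^{-1}\|v_1\|_{H^1}\lesssim\kk e^\tau+\gamma\mm.
\end{equation}
Also, $v_1$ is $O(L^{-\infty}\mm e^\tau)$ for $|X|\ge L$.

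Consequently $v_0+v_1$ solves the linearization of \eqref{diff} at $U$, without $E'$, up to $O(L^2\epsilon^2\mm e^\tau)$ in $L^2$. Moreover $\|v_2(0)\|_{L^2}\lesssim L\epsilon^2\mm$. In the $L^2$ estimate for the linearized equation, only the term $iU^2\bar v_2$ contributes. Hence
$$\frac d{d\tau}\|v_2\|_{L^2}\le(1+5L^{-1})\|v_2\|_{L^2}+CL^2\epsilon^2\mm e^\tau+C\|v\|_{L^2}^{\frac32}+\|E'\|_{L^2}$$
as long as $\|v\|_{L^2}\le1$. While $\|v_2\|_{L^2}\le\epsilon\kk e^\tau$, we have $\|v\|_{L^2}\lesssim L\mm+\epsilon\kk e^\tau$. Gronwall's inequality then gives
$$\|v_2\|_{L^2}\lesssim e^\tau\Big(L^3\epsilon^2\mm+(L\mm)^{\frac32}+\epsilon\kk(\epsilon\kk e^\tau)^{\frac12}\Big)\lesssim\epsilon\kk e^\tau\Big(L^{-1}+(\epsilon\kk e^\tau)^{\frac12}\Big).$$
This closes up to the time at which $\epsilon\kk e^\tau=c_1$, where $c_1$ is a small absolute constant. That time is less than $\tau_*$. At that time $\|v_1\|_{L^2}\approx c_1$ by \eqref{v1}, while $\|v_0+v_2\|_{L^2}\lesssim c_1^{3/2}$. Since $v_1$ has frequency close to $\pm1$, we get $\|v_X\|_{L^2}\gtrsim c_1$. As $\|U_X\|_{L^2}\lesssim\gamma L^{-\frac12}$, the proposition follows.
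\end{proof}

\section{Proof of Theorem \ref{chain}}\label{s:proof}

\subsubsection*{Step 1. Choice of the data}
Let $\theta=(\theta_j)\in\prod_{j=j_0}^n\Theta_j$, and let $U_j$ be the envelopes given by Proposition \ref{apriori}. The function $U_j-U_j(0)+\theta_j$ has data $\theta_j$. It solves \eqref{nls} with a forcing $E_j(\theta)$, which is continuous in $\theta$ and has size at most $h_j^{1/3}$ in $L^\infty H^1$. By Proposition \ref{shadow}, the map
$$\theta\mapsto\big(\tilde U[E_j(\theta)](0)\big)_j$$
is a continuous self-map of $\prod\Theta_j$. Let $\theta$ be a fixed point, which exists by Schauder's theorem. By uniqueness for \eqref{nls} in $H^1$,
\begin{equation}\label{coherent}
\|U_j^0-U_j^*\|_{L^\infty H^1}\le L_j\epsilon_j^2+h_j\qquad\text{for all }j.
\end{equation}
This proves the first claim of the theorem.

We prove the second claim by downward induction on $j$. Fix $j$, and assume the claim for $j+1$ if $j<n$. Let $d=x_{j+1}$ and $\Lambda=\log d$. We write $\delta$ for the difference between quantities belonging to $\uu^1$ and to $\uu^0$. Let $\vv^0,\vv^1$ and $g^0,g^1$ be given by Proposition \ref{far}. If $j=n$, we take $\vv=\uu$ and $g=1$.

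\subsubsection*{Step 2. The change of gravity}
Let $j<n$. In this step $t$ is the original time, and a prime on a parameter indicates level $j+1$. Set $\DD=\delta\|\D_XU_{j+1}\|_{L^2}^2$, extended by zero to $t<0$. The data of $\uu^0_{j+1}$ and $\uu^1_{j+1}$ are equal if $j+1<n$, and differ by $O(d^{-10})$ otherwise. By \eqref{g}, \eqref{micro} and Lemma \ref{pot},
$$\delta g=\ddot{\mathcal V},\qquad\mathcal V(0)=\dot{\mathcal V}(0)=0,\qquad\Big|\int_0^t(\mathcal V+\mathsf s\DD)\,dt\Big|\les\mathsf sh'^\kappa,\qquad\mathsf s=\frac{h'^3}{16\pi\lambda'^3d^2}.$$

Let $\DD_*$ be the convolution of $\DD$ with a smooth probability density adapted to $[0,h'^\kappa]$. Differentiate $\DD$ repeatedly using \eqref{nls}, each time setting aside the terms that contain $E$. This gives functions $\DD_0=\DD,\DD_1,\dots,\DD_4$, negligible at $t=0$, with
$$|\DD_k|\le L'^C,\qquad\dot\DD_k=\DD_{k+1}+\tO(h'^{\frac12}).$$
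Therefore $|\DD-\DD_*|\les h'^\kappa$, and $|\D_t^k\DD_*|\le L'^C$ for $k\le4$. We conclude that
\begin{equation}\label{split}
\delta g=4m+\dddot e,\qquad m=-\tfrac14\mathsf s\ddot\DD_*,\qquad|e|\les\mathsf sh'^\kappa.
\end{equation}
The functions $m,e,\dot e,\ddot e$ vanish at $t=0$, and they and their first derivatives are $O(d^{-2})$.

We now verify \eqref{signal} in the variable $\tau=\gamma_jt$. By the first claim of the theorem, $\DD\ge-C\gamma'^2/L'$ at all times. By the induction hypothesis, $\|\D_XU^1_{j+1}\|_{L^2}\ge c_0$ at some time $t\le t_{j+1}\ll\gamma_j^{-1}$. By \eqref{nls}, the derivative of $\|U_X\|_{L^2}^2$ in the slow time of level $j+1$ is $O(L'^{1/2})$ while $\|U_X\|_{L^2}\le1$. So $\DD\ge c_0^2/8$ on a time interval of length at least $c/(\gamma'L'^{1/2})$. Hence
$$\int_0^{\gamma_j}\DD_*e^{-2\sigma\tau}\,d\tau\ge\frac c{\gamma'L'^{1/2}}-\frac{C\gamma'^2}{L'}\ge\frac4{L'},\qquad\sigma\in[\tfrac12,1].$$
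Integrate by parts twice. The boundary terms vanish at $0$, and carry a factor $e^{-\gamma_j}$ at $\gamma_j$. We obtain
$$\Big|\int_0^{\gamma_j}me^{-2\sigma\tau}\,d\tau\Big|\ge\frac{\mathsf s}{L'},\qquad\frac{\mathsf s}{L'}\lesssim\mm\le\mathsf sL'^C.$$
Since $L'=L_j^b$, this is \eqref{signal} with $C_1=Cb$, and we fix $N=Cb+10$.

If $j=n$, we instead let $m$ be the constant $-d^{-2}$, and \eqref{signal} is clear. In both cases,
\begin{equation}\label{msize}
\lambda_{j+1}^{-5}d^{-2}\le\mm\le d^{-2},\qquad\tau_*\le3\Lambda=\gamma_jt_j.
\end{equation}
From now on we restrict to $t\le t_j$.

\subsubsection*{Step 3. The lower levels}
The parts $\vv_k=[\vv]_k$, $k\le j$, satisfy
$$\D_t\vv_k=\FF(\vv_k)+(g-1)\GG(\vv_k)+\ff_k,$$
where $\ff_k$ now denotes $[\FF(\vv)]_k-\FF(\vv_k)$ plus the error in Proposition \ref{far}. We must show that the levels $k<j$ do not feed back on level $j$. Set
$$\Delta_k=\lambda_k^{3}\|\delta\vv_k\|_{0,0},\qquad\Delta_k'=\sup_{|\alpha-x_k|=r}|\delta\vv_k|,\qquad\Delta=\sum_{k\le j}(\Delta_k+\Delta_k'),$$
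with the first norm taken in level $k$ units. Both solutions are bounded in a strip of width $\frac34$ in level $k$ units, and on an annulus around the circle. So Fourier or Laurent modes above $C\Lambda$ contribute $O(d^{-10})$. Up to such errors, derivatives and Cauchy projections of differences cost only a factor $\Lambda^C$.

On the real line, the Wiener norms of $\delta Y,\delta R,\delta M,\delta K$ are thus at most $\Lambda^C\Delta$. By \eqref{refl} and the maximum principle, the same bound holds for their suprema on the circles. Integrating the equation on the circles gives
\begin{equation}\label{d1}
\Delta_k'(t)\le\Delta_k'(0)+\Lambda^C\int_0^t(\Delta+d^{-2})\,dt'.
\end{equation}
Next we take differences in the proof of \eqref{force}. Each term has a factor from another disc, evaluated near $x_k$. Hence
\begin{equation}\label{d2}
\lambda_k^{4}\|\delta\ff_k\|_{0,0}\le\Lambda^Cx_k^{-\frac12}\Delta+d^{-2.4}.
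\end{equation}

For $k<j$ we claim that
\begin{equation}\label{d3}
\Delta_k(t)\le\Lambda^C\gamma_{j-1}^{401}\int_0^t(\Delta+\lambda_j^Cd^{-2})\,dt'+d^{-5}.
\end{equation}
If $\lambda_k$ is at most a fixed power of $\Lambda$, this follows from the equation for $\vv_k$ directly. Otherwise $h_k\Lambda^C\ll1$, so the normal form of Section \ref{s:nf} is bi-Lipschitz on our differences. The Wiener norm of the solution and its derivatives is $O(L_k^2h_k)$. The nonlinearity in \eqref{nf} therefore has Lipschitz constant $\Lambda^CL_k^4h_k^2$. In the original time this is $O(\Lambda^C\gamma_k^{401})$, which proves \eqref{d3}.

If $b>402$, then $j\Lambda^C\gamma_{j-1}^{401}t_j\ll1$ by \eqref{hier}. Summing \eqref{d1} and \eqref{d3}, we get $\Delta(t)\lesssim\sup_{[0,t]}\Delta_j+\lambda_j^Cd^{-2}$. Then \eqref{d2} gives
\begin{equation}\label{d4}
\|\delta\ff_j(t)\|_{0,0}\le x_j^{-\frac13}\big(\sup_{[0,t]}\|\delta\vv_j\|_{0,0}+d^{-2}\big).
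\end{equation}

\subsubsection*{Step 4. Reduction to a damping term}
For a vector field $\mathcal X$, write $\ad\mathcal X=D\FF\cdot\mathcal X-D\mathcal X\cdot\FF$. Suppose that $\ww_t=\FF(\ww)+\ff$ with $\ff=O(x_j^{-\frac12})$, and that $a(t)$ and $\dot a(t)$ are $O(d^{-2})$. By Taylor's formula, $\ww'=\ww-a\mathcal X(\ww)$ solves
$$\ww'_t=\FF(\ww')+\ff-\dot a\mathcal X(\ww')+a\ad\mathcal X(\ww')+O(x_j^{-\frac13}d^{-2}).$$

Let $j<n$. We apply this rule to $\vv_j^1$, whose equation contains $\delta g\,\GG$ in addition to the terms in the equation for $\vv_j^0$. Recall \eqref{split}. Three substitutions, with $a=\ddot e,\dot e,e$, replace $\dddot e\,\GG$ by $e\ad^3\GG$. This term is $\tO(\lambda_j^C\mathsf sh_{j+1}^\kappa)$. Since $\lambda_{j+1}=\lambda_j^{b^2}$, it is $O(h_j^{20}\mm)$ if $b$ is large. This fixes $b$.

Next let $\mathcal S(W,Q)=(0,Q)$. By the homogeneity of \eqref{ww} in $Q$, we have $\ad\mathcal S=\FF-2\GG$. The substitution with $(a,\mathcal X)=(2m,\mathcal S)$ therefore replaces $4m\GG$ by $-2\dot m\mathcal S+2m\FF$. A last substitution, with $(a,\mathcal X)=(2\int_0^tm,\FF)$, removes $2m\FF$. None of the substitutions changes the data.

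Call the result $\ww^1$, and set $\ww^0=\vv_j^0$. If $j=n$, set $\ww^i=\uu_n^i$ for $i=0,1$. We pass to level $j$ units. The $\ww^i$ are within $O(h^\infty)$ of the $\uu_j^i$ in the norms $\|\cdot\|_{\frac12,k}$, and they solve \eqref{ww} up to $O(h^\infty)$. Let $u^i$ be their normal form variables, and put
$$\varrho(\tau)=\mm+h^{-\frac12}\sup_{[0,\tau]}\|\delta u\|_{L^2}.$$
By \eqref{hier}, \eqref{msize} and \eqref{d4},
\begin{equation}\label{wdiff}
\D_t\delta\ww=\FF(\ww^1)-\FF(\ww^0)-2\dot m\,\mathcal S(\ww^1)+O(h^{10}\varrho).
\end{equation}

\subsubsection*{Step 5. The difference of the envelopes}
We now use unweighted norms. As in Step 3, derivatives of differences cost $\Lambda^C=\tO(1)$. Note that $\dot m=\frac12h^2m'$, where $m'=dm/d\tau$. In the normal form variables, \eqref{wdiff} becomes
$$(\D_t-\LL)\delta u=\delta\NN_3(u)-\dot m\,(p,-p)+\tO(h^{\frac72}\varrho),$$
where $p$ belongs to $\ww^0$. In particular $\|(\D_t-\LL)\delta u\|_{L^2}\les h^{\frac52}\varrho$. If $j<n$, then $\delta u(0)=0$ and $m(0)=0$. If $j=n$, then \eqref{data} gives $\delta u(0)=-m(0)(p,0)+\tO(h^{\frac32}\mm)$.

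We claim that
\begin{equation}\label{doff}
\|(1-\Pi_0)\delta u\|_{L^2}\les h^{\frac12+\kappa}\varrho.
\end{equation}
In $\delta\NN_3$ we replace the two factors other than $\delta u$ by their cores, using \eqref{core}, and apply Lemma \ref{trans} with $w=\delta u$. For the source and the data in the $+$ component, we use $\|(1-\Pi_0)p\|_{L^2}\les h^{\frac12+\nu}$. In the $-$ component, the source $\dot mp$ has phase of size about $2$. One integration by parts in time bounds its contribution by $\tO(h^{\frac52}\mm)$. This proves \eqref{doff}.

Let $U$ and $U+v$ be the envelopes of $\ww^0$ and $\ww^1$. By \eqref{doff}, $\varrho\lesssim\mm+\sup\|v\|_{L^2}$. By \eqref{core} and \eqref{doff}, we may replace every factor in $\delta\NN_3$ by its projection $\Pi_0$, and then the symbol by $\frac i2$, with error $\tO(h^{\frac52+\kappa}\varrho)$. Expanding $|D|^{\frac12}$ as in Section \ref{s:long}, we find that $v$ solves \eqref{diff} with $\|E'\|_{L^2}\les h^\kappa\varrho$.

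Together with \eqref{coherent} and Step 2, this verifies all the hypotheses of Proposition \ref{amplify}. Hence $\|\D_X(U+v)\|_{L^2}\ge2c_0$ at some time $t\le t_j$. Since $U+v=U_j^1+O(h^\infty)$, the induction is complete, and Theorem \ref{chain} is proved. \qed

\appendix

\section{Holomorphic Continuation}\label{s:hol}

In this appendix we prove Proposition \ref{hol}.

\subsection{The Exterior Region}

We use the original units and the differentiated system
\begin{equation}\label{yr}
Y_t+FY_\alpha+(1-Y)F_\alpha=0,\qquad R_t+FR_\alpha+(1-Y)K_\alpha=iY.
\end{equation}
Let $\mathsf n(t)$ be the norm in (B1), and let $\varepsilon_0=\sum_{j\ge j_0}\lambda_j^{-1/10}$. By (B3), the functions $Y,R,M,K$ are $O(\varepsilon_0)$ in $C^{1/10}\cap L^2(\R)$, and hence in $C^{1/10}$ of the lower half plane. By \eqref{refl}, $F$ and $K$ are $O(\mathsf n+\varepsilon_0)$ in $C^{1/10}(\mathcal O_t)$.

Let $\mathsf d$ denote the distance to $\D\mathcal O_t$. For holomorphic $G$, the $C^{1/10}(\mathcal O_t)$ norm is equivalent to $\sup|G|+\sup\min(1,\mathsf d)^{9/10}|G'|$. Cauchy's estimates and \eqref{yr} give
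$$|\D_t(Y,R)|\lesssim(\mathsf n+\varepsilon_0)(1+\mathsf d^{-\frac9{10}}),\qquad|\D_t\D_\alpha(Y,R)|\lesssim(\mathsf n+\varepsilon_0)(1+\mathsf d^{-\frac{19}{10}}).$$
At a fixed point, $\mathsf d$ decreases with speed $C_0$. Integrating in time, we obtain
$$\mathsf n(t)\le C\varepsilon_0+CC_0^{-\frac9{10}}\sup_{[0,t]}\mathsf n+C\int_0^t\mathsf n\,dt'.$$
For large $C_0$ this gives $\mathsf n\lesssim\varepsilon_0$, which improves (B1).

\subsection{The Local Equations}

We have $(\D_t+F\D_\alpha)Z=0$, $\omega_z=Y$ and $f_z=R$. So \eqref{ww} reads $\omega_t=-F$ and $f_t=i\omega-K$. By \eqref{refl}, this is
\begin{equation}\label{local}
\omega_t+\bar R\omega_z+(1-\bar Y)f_z=-\bar M,\qquad f_t+\bar Rf_z-i\omega=\bar K,
\end{equation}
where the barred functions are evaluated at $\alpha=z-\omega$. These functions are holomorphic in the upper half plane and are determined by the solution on the real line. Above the surface, \eqref{local} is thus a local first order system with known coefficients.

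We now use level $j$ units. By \eqref{force}, the barred functions agree on $\mathcal R_t$ with those of $\uu_j$ up to $O(h^\infty)$, and (B3) controls all their derivatives. On the support of $\chi'$, all the functions involved are $O(h^\infty)$ in every Sobolev norm. We will discard errors of these two kinds without comment.

For $\Im\beta\le y-h^{\frac34}$, the point $\alpha=\zeta-\Omega=\beta+\tO(h)$ lies below the line $\Im\alpha=y$, so (B3) applies. We cross the remaining layer, of width $2h^{\frac34}$, using (B2). This gives, on all of $\mathcal R_t$,
\begin{equation}\label{top}
(\Omega,\Psi)=(p,p)+\tO(h^{\frac{13}{12}})
\end{equation}
for $\Omega$, $\Omega_\beta$ and $\Psi_\beta$, both in $L^\infty$ and in $L^2$ of horizontal lines.

Restrict to the top line $\beta=x+i(y(t)+h^{\frac34})$, and take time derivatives at fixed $x$. Then \eqref{local} becomes
\begin{equation}\label{line}
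\begin{aligned}
\Omega_t+(i\lambda^{-\frac12}+\mathsf v)\Omega_x+\mathsf a\Psi_x&=-\bar M(\alpha),\\
\Psi_t+(i\lambda^{-\frac12}+\mathsf v)\Psi_x-i\Omega&=\bar K(\alpha),
\end{aligned}
\end{equation}
where
$$\mathsf v=\frac{\bar R(\alpha)-\zeta_t}{\zeta_\beta},\qquad\mathsf a=\frac{1-\bar Y(\alpha)}{\zeta_\beta},\qquad\alpha=\zeta-\Omega.$$
The linear terms in $\mathsf a-1$ cancel. For $\mathsf v$ we expand at $\beta$, omitting the index $j$:
\begin{align*}
\bar R(\alpha)&=\bar Q_\beta-\bar Q_\beta\bar W_\beta-(\bar W+\Omega)\bar Q_{\beta\beta}+\tO(h^3),\\
\zeta_t&=\bar Q_\beta+\bar M-\bar Q_\beta\bar W_\beta-\bar W\bar Q_{\beta\beta}+\tO(h^3).
\end{align*}
Hence $\mathsf v=-\Omega\bar Q_{\beta\beta}-\bar M+\tO(h^3)$. By (B3), $\bar Q_{\beta\beta}=-\bar p+\tO(h^{\frac43})$ and $\bar M=\tO(h^{\frac73})$. The product $p\bar p$ has frequency $O(h^{1-\nu})$, so its value at $\beta$ is $|p(x)|^2+\tO(h^{3-\nu})$. With \eqref{top}, we conclude that
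\begin{equation}\label{coef}
\mathsf a=1+\tO(h^2),\qquad\mathsf v=|p(x)|^2+\tO(h^{\frac{25}{12}}).
\end{equation}
The point is that $\mathsf v$ is real up to an error much smaller than $\lambda^{-\frac12}=h^2/(2\gamma)$.

\subsection{Energy Estimate}

Let $\mathsf N_k=\|\chi\Omega\|_{H^k}+\|\chi\Psi_x\|_{H^{k-1/2}}$ on the top line. By \eqref{top}, $\mathsf N_0\les h^{\frac12}$. The derivatives of $\mathsf a$ and $\mathsf v$ with respect to $\Omega$ are $\tO(h)$, and those of $\bar M(\alpha)$ and $\bar K(\alpha)$ are $\tO(h^2)$. By the Moser estimate, on the support of $\chi$,
\begin{gather*}
\|\mathsf a-1\|_{H^k}+\|\mathsf v-|p|^2\|_{H^k}\les h(\mathsf N_k+h^{\frac12}),\\
\|\bar M(\alpha)-\bar M(\beta)\|_{H^k}+\|\bar K(\alpha)-\bar K(\beta)\|_{H^k}\les h^2(\mathsf N_k+h^{\frac12}).
\end{gather*}

Let $\mathsf P$ be a smooth multiplier equal to $|\xi|^k$ for $\xi\le-2$ and to $0$ for $\xi\ge-1$. Set
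$$\mathcal E=\|\mathsf P\chi\Omega\|_{L^2}^2+\||D|^{\frac12}\mathsf P\chi\Psi\|_{L^2}^2.$$
By holomorphy, the frequencies $\xi\ge-2$ of $\chi\Omega$ and $\chi\Psi_x$ are controlled by their values on the line $\Im\beta=\frac12$. There all norms are $\tO(h^{\frac12})$, by (B3).

We differentiate $\mathcal E$ using \eqref{line}. The terms $\Psi_x$ and $-i\Omega$ cancel. The term $i\lambda^{-\frac12}\D_x$ is dissipative on negative frequencies. The real transport term $|p|^2\D_x$ contributes $\tO(h^2\mathsf N_k^2)$. The functions $\bar M(\beta)$ and $\bar K(\beta)$ have positive frequencies, so $\mathsf P$ annihilates them. The remaining terms are estimated in $H^{k-\frac12}\times H^k$ by \eqref{top}, \eqref{coef} and the product estimate. This yields
$$\dot{\mathcal E}+c\lambda^{-\frac12}\mathsf N_{k+\frac12}^2\les h^{\frac{25}{12}}\mathsf N_{k+\frac12}^2+h^2\mathsf N_{k+\frac12}(\mathsf N_k+h^{\frac12})+h^3.$$
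The first term on the right is absorbed on the left. For the second we use $\mathsf N_k\lesssim\varepsilon\mathsf N_{k+\frac12}+\varepsilon^{-2k}\mathsf N_0$, with $\varepsilon$ an arbitrarily small power of $h$. We obtain $\dot{\mathcal E}\les h^3$, and so $\mathsf N_k\les h^{\frac12}$ for every $k$.

By holomorphy, the same bounds hold on all horizontal lines of $\mathcal R_t$. This improves (B2). Over the middle half of $\mathcal R_t$, the line $\Im\alpha=y(t)$ corresponds to a Lipschitz graph inside $\mathcal R_t$. The chain rule and the trace inequality therefore give \eqref{high}.

\subsection{Continuation}

Let $t_0<t_*$. The system \eqref{yr} is polynomial and of first order in the scale of Sobolev spaces of functions holomorphic in a strip. The abstract Cauchy--Kowalevski theorem \cite{Nis} therefore continues the solution in a thin strip about the real line. The time of existence depends on $n$ but not on $t_0$. This supplies the coefficients in \eqref{local}, which are continuous in time and holomorphic in space. We then continue the solution above the thin strip using \eqref{local}.

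The principal matrix of \eqref{local} is triangular, with both diagonal entries equal to $\bar R$. Fix $\varepsilon>0$. Suppose that $(\omega,f)(t_0)$ is holomorphic with bounded derivative in a disc of center $z_0$ and small radius $\delta$. Let $\bar R_0$ be the value of $\bar R$ at the center. Pass to the frame moving with velocity $\bar R_0$, and multiply $f$ by a large constant. The principal matrix is then $O(\varepsilon)$. Rescale space by $\delta$, time by $\delta/\varepsilon$, and the increments of the unknowns by a large multiple of $\delta$. The data and coefficients are now bounded by absolute constants. By the Cauchy--Kowalevski theorem, the solution is holomorphic in the disc
$$|z-z_0-(t-t_0)\bar R_0|<\delta/2\qquad\text{for }0\le t-t_0\le c\delta/\varepsilon,$$
with $c$ absolute. By uniqueness, these local solutions agree on overlaps and with the solution in the thin strip.

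Since $\varepsilon$ is arbitrary, the domain of holomorphy recedes no faster than the flow of $\bar R$. Our regions recede strictly faster. For $\mathcal O_t$ this holds because $C_0$ is large. For the top line of $\mathcal R_t$ it holds because $\lambda^{-\frac12}+\Im\mathsf v>0$, by \eqref{coef}. The lateral sides of $\mathcal R_t$ are far inside $\mathcal O_t$. Near infinity the continuation is bounded, so it is holomorphic at infinity, and it vanishes there because it decays along the real line.

The solution is therefore holomorphic near the closed regions in (B1) and (B2) for $t_0<t\le t_0+t'$. By the bounds already proved, $t'>0$ is independent of $t_0$. Taking $t_0$ close to $t_*$ completes the proof of Proposition \ref{hol}.

\end{document}
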